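\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newcommand{\LP}{\mathsf{OPT}_{\mathsf{LP}}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathcal R}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\spn}{span}

\title{Routing in Undirected Graphs with Constant Congestion\\ and Sublogarithmic Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Edge Disjoint Paths with Congestion problem, the input is an undirected graph with $k$ demand pairs and an integer $c$. The task is to connect as many pairs as possible while using no edge more than $c$ times.

We give an efficient randomized algorithm with approximation factor $(\log k)^{O(1/c)}\cdot\poly\log\log k$ for every congestion $c\ge2$. In particular, for every fixed $0<\delta<1$, congestion $O(1/\delta)$ suffices for an $O(\log^\delta k)$-approximation. The best previous factor for any constant congestion was a fixed, large power of $\log k$. Our bound matches the known $(\log n)^{\Omega(1/c)}$ hardness up to the constant in the exponent. We also obtain a constant-factor approximation with congestion $\poly\log\log k$.
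\end{abstract}

\section{Introduction}
Let $G$ be an undirected graph and let $(s_1,t_1),\ldots,(s_k,t_k)$ be pairs of its vertices, called \emph{demand pairs}. A \emph{routing} connects some of the pairs by paths, and it has \emph{congestion} $c$ if no edge lies on more than $c$ of the paths. Let $\opt$ be the largest number of pairs routable with congestion $1$. Let $\LP\ge\opt$ be the value of the multicommodity flow relaxation, and let $n$ be the size of the instance. The Edge Disjoint Paths with Congestion problem (\textsf{EDPwC}) asks how close to $\opt$ an efficient algorithm can get if it is allowed congestion $c$.

Randomized rounding~\cite{RT} loses only a constant factor once $c=\Omega(\log n/\log\log n)$. Andrews~\cite{And} brought the congestion down to $\poly\log\log n$, at the price of a $\poly\log n$ factor. Chuzhoy~\cite{Chu} then obtained the factor $O(\log^{23.5}k\log\log k)$ with congestion $14$, and Chuzhoy and Li~\cite{CL} obtained $\poly\log k$ with congestion $2$. As far as we know, the latter is still the best result for constant congestion. These last three algorithms all start with the well-linked decomposition of~\cite{CKS}, which by itself accounts for a factor $O(\log^2k)$, whatever the congestion.

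The known lower bound behaves differently. Andrews et al.~\cite{ACGKTZ} proved hardness $(\log n)^{(1-\eps)/(c+1)}$ for all fixed $\eps>0$ and all $c\le O(\log\log n/\log\log\log n)$, assuming $\mathsf{NP}\not\subseteq\mathsf{ZPTIME}(n^{\poly\log n})$. Here the exponent tends to zero as $c$ grows. We show that the same is true of the upper bound, and at the same rate.

\paragraph{Other related results}
For $c=1$ there is an $O(\sqrt n)$-approximation~\cite{CKSsqrt}, and the problem is $2^{\Omega(\sqrt{\log n})}$-hard unless $\mathsf{NP}$ has quasi-polynomial time algorithms~\cite{CKN}. Planar graphs admit a constant factor with congestion $2$~\cite{SS}. Polylogarithmic factors with constant congestion are known for node capacities~\cite{CE} and for integral concurrent flow~\cite{CCEL}. The overhead of flow-expander decompositions was recently reduced to $\log^{1+o(1)}n$~\cite{BJS,Ana}, but it cannot go below $\Omega(\log n)$.

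\paragraph{Our results and techniques}
We prove the following theorem. Here and below we assume $k\ge16$.

\begin{theorem}\label{thm:main}
There are an absolute constant $A$ and a randomized polynomial-time algorithm with the following guarantee. Given an undirected graph, $k$ demand pairs and an integer $c\ge2$, the algorithm w.h.p.\ routes at least
\[\frac{\LP}{(\log k)^{A/c}\,(\log\log k)^{A}}\]
of the pairs with congestion at most $c$.
\end{theorem}

For $c\le O(\log\log n/\log\log\log n)$ the denominator is $(\log n)^{O(1/c)}$. So for every $c\ge2$ covered by~\cite{ACGKTZ}, and under their assumption, the best achievable factor is $(\log n)^{\Theta(1/c)}$. We have not optimized $A$, and it is large. Theorem~\ref{thm:main} improves on earlier work once $c$ exceeds an absolute constant. For small values such as $2$ or $14$ it only restates~\cite{CL}.

\begin{corollary}\label{cor:most}
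For every $0<\delta\le1/2$, one can efficiently route $(1-\delta)\LP$ pairs with congestion $\log(1/\delta)\cdot\poly\log\log k$.
\end{corollary}

We do not decompose the demand pairs into well-linked instances. Instead we apply randomized rounding at a rate $\eps=(\log n)^{-O(1/c)}$, so that any given edge is overloaded with probability $1/\poly\log n$. A long path will still meet many overloaded edges. We delete the affected segments and reconnect what remains through a \emph{repair network}. This network may waste a polylogarithmic factor of the capacity, because it carries very little of the traffic.

There are three obstacles. First, a repair network need not exist in $G$. We show that if its construction fails, then some part of the graph with a polylogarithmic boundary can be compressed, at a total loss of $\poly\log\log n$. Second, overloads are correlated: a few sampled paths that run along a cut can damage all the paths crossing it. We prevent this by shortcutting each path at random, which bounds its influence on every cut of a R\"acke tree. Third, this gives a bound in terms of $n$. We therefore first reduce the size of the instance to $2^{O(\log^2k)}$, losing only constant factors.

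Several ingredients come from earlier work. The loop that either succeeds or improves a clustering is Chuzhoy's~\cite{Chu}. Routing between groups of terminals and replacing clusters by expanders follow the journal version~\cite{ChuJ} of that paper. Splitting a highly connected graph at random is due to Rao and Zhou~\cite{RZ}, and creating high connectivity by contraction is due to Andrews~\cite{And}. Our shortcuts are similar in spirit to flow shortening~\cite{KS}. The size reduction is related to the sparsifiers of~\cite{ChuS}, which also contract subgraphs that route well, but concern fractional routings.

\section{Preliminaries and Notation}

\paragraph{Problem Definition}
Parallel edges and repeated pairs are allowed, and $n=|V|+|E|+k$. The vertices occurring in demand pairs are the \emph{terminals}, and they form the set $\T$. A \emph{fractional solution} $f$ puts non-negative weights on simple paths joining demand pairs, with total weight at most $1$ for each pair and on each edge. Its total weight is $|f|$, and $\LP$ is the maximum of $|f|$. We always take $f$ to have polynomial support.

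The \emph{standard transformation} (see~\cite[Section 2]{Chu}) adds pendant terminals and replaces high-degree vertices by grids. Afterwards all degrees are at most $4$, and every terminal is a leaf belonging to one pair. The size grows polynomially. Fractional routings carry over to the new graph, and integral routings carry back, with no increase in congestion.

\begin{theorem}[\cite{Chu,CL}]\label{thm:CL}
One can efficiently route $\LP/\rho(k)$ pairs with congestion $2$, where $\rho(k)=\poly\log k$.
\end{theorem}

\paragraph{General Notation}
We write $\out(S)$ for the set of edges leaving a vertex set $S$. Logarithms are binary, and ``efficient'' means randomized polynomial time. All the routings we compute can be checked, so we repeat randomized steps until they succeed. Walks are shortened to paths without comment.

For a vertex set $X$ in a connected graph, a \emph{reduced tree} for $X$ is obtained from a minimal subtree containing $X$ by suppressing the degree-$2$ vertices outside $X$. It has at most $2|X|$ vertices, and its edges represent edge-disjoint paths.

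\paragraph{Cuts and Flows}
Consider demands among $d$ vertices. If every cut has at least $\beta(d)=O(\log d)$ times as many edges as the demand it separates, then the demands can be routed fractionally with congestion $1$~\cite{AR,LLR}. Sparsest cut has an $O(\sqrt{\log n})$-approximation~\cite{ARV}. For every integer $j\ge 1$, a $K$-edge-connected graph on $n$ vertices has at most $n^{2j}$ cuts with at most $jK$ edges~\cite{Kar}.

\begin{theorem}[\cite{Rae,HHR}]\label{thm:tree}
For a connected graph $Q$ on at most $n$ vertices, one can efficiently find a tree with at most $2n$ edges and with leaf set $V(Q)$, such that the following holds. For a tree edge $\tau$, let $\delta_\tau$ be the set of edges of $Q$ whose ends are separated by $\tau$. If each $\tau$ separates at most $|\delta_\tau|$ units of a given set of demands, then these demands can be routed fractionally in $Q$ with congestion $\kappa(n)=O(\log^2n\log\log n)$.
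\end{theorem}

\paragraph{Well-Linked Decompositions}
Let $0<\alpha\le1$. A graph is \emph{$\alpha$-well-linked for} a vertex set $X$ if $|\out(S)|\ge\alpha\min\{|X\cap S|,|X\setminus S|\}$ for all $S$. It is an \emph{$\alpha$-expander} if this holds with $X$ its whole vertex set. For $C\subseteq V(G)$, let $G_C$ consist of $G[C]$ and the edges of $\out(C)$, each ending at its own new pendant vertex. We call $C$ \emph{$\alpha$-well-linked} if $G_C$ is $\alpha$-well-linked for these pendant vertices.

\begin{theorem}[{\cite[Corollary 1]{Chu}}]\label{thm:wl}
If $|\out(S)|\le b$ and $b>8$, then $S$ can be efficiently partitioned into $\alpha(b)$-well-linked sets $W$, such that $|\out(W)|\le b$ for each $W$ and $\sum_W|\out(W)|\le2|\out(S)|$. Here $\alpha(b)=\Omega(1/\log^{3.5}b)$.
\end{theorem}

\paragraph{The Grouping Technique}
We use the following form of a tool from~\cite{ANF}; see also~\cite[Theorem 5]{Chu}.

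\begin{theorem}\label{thm:group}
A multiset of at least $p$ vertices of a tree can be efficiently partitioned into groups of size between $p$ and $3p$ that are spanned by edge-disjoint subtrees.
\end{theorem}

The next theorem is a variant of a result in~\cite{ChuJ}. Appendix~\ref{app:groups} derives it from~\cite{Chu}.

\begin{theorem}\label{thm:ports}
There is an integer $z(d,\alpha)\le\poly\log d/\alpha$ with the following property. Let a connected graph be $\alpha$-well-linked for $X$, where $|X|\le d$. Let $X_1,\ldots,X_r\subseteq X$ be disjoint sets of size at least $z(d,\alpha)$, spanned by edge-disjoint trees. Then any collection of pairs of vertices of $\bigcup_iX_i$ that has at most $h$ endpoints in each $X_i$ can be efficiently routed with congestion $O(h)$.
\end{theorem}

Endpoints are always counted with multiplicity.

\paragraph{A Tail Bound}
Let $X_1,\ldots,X_m\in[0,\Lambda]$ be revealed in order, and let $\mu_i$ be the expectation of $X_i$ given everything revealed earlier. Then
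\begin{equation}\label{eq:tail}
\Pr\Big[\sum_iX_i>2\sum_i\mu_i+\Lambda t\Big]\le e^{-t}.
\end{equation}
Indeed, $e^x\le1+2x$ on $[0,1]$, so $\exp(\sum_{i\le j}(X_i-2\mu_i)/\Lambda)$ is a supermartingale, and Markov's inequality applies.

\section{The Algorithm}

\subsection{The Starting Point}
Theorem~\ref{thm:main} follows from two statements. The first is proved in Appendix~\ref{app:size}, and the second in the rest of this section.

\begin{theorem}\label{thm:size}
Any instance can be efficiently turned into an instance of size $2^{O(\log^2k)}$, on a subset of the demand pairs, whose fractional optimum is $\Omega(\LP)$. A routing with congestion $h$ in the new instance efficiently yields a routing of the same pairs with congestion $O(h)$ in the original one.
\end{theorem}

\begin{theorem}\label{thm:n}
Given an instance of size $n$ and an integer $1\le h\le\log n$, one can efficiently route $\Omega\big(\LP/((\log n)^{O(1/h)}\poly\log\log n)\big)$ pairs with congestion $O(h)$.
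\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:most}]
Composing the two theorems gives congestion at most $c_0h$, for an absolute constant $c_0$. If $c<c_0$, use Theorem~\ref{thm:CL}. Otherwise take $h=\lfloor\min\{c/c_0,\log n'\}\rfloor$, where $n'$ is the size of the reduced instance. Since $\log n'=O(\log^2k)$, and $(\log n')^{1/\log n'}=O(1)$, Theorem~\ref{thm:main} follows.

For the corollary, apply Theorem~\ref{thm:main} repeatedly to the unrouted pairs, with $c=\lceil\log\log k\rceil$. Its factor is then $\rho'=\poly\log\log k$. After $x$ pairs have been routed, the others have fractional optimum at least $\LP-x$. Each round therefore multiplies $\LP-x$ by at most $1-1/\rho'$, and $\lceil\rho'\ln(1/\delta)\rceil$ rounds suffice.
\end{proof}

We turn to Theorem~\ref{thm:n}. We may assume that $n$ exceeds a large constant, since otherwise one pair is enough. Apply the standard transformation. By treating components separately, assume that $G$ is connected and $\LP\ge1$. Fix an integer $\ell=\Theta(\log n)$ such that all instances considered below have size at most $2^\ell$. In particular, $h\le\ell$.

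We first discard most of the pairs that carry little flow. Let $x_i$ be the flow of pair $i$ in an optimal fractional solution. Keep each pair independently with probability $p_i=\min\{1,100\ell x_i\}$, and divide its flow by $p_i$. A pair with $p_i<1$ contributes at most $1/(100\ell)$ to the value and to each edge load. By the Chernoff and Markov inequalities, with probability at least $1/2$ all loads are at most $2$, the value is at least $\LP/2$, and at most $400\ell\,\LP$ pairs are kept. Halving the flow, we get a fractional solution $f_0$ and a terminal set $\T$ with
\begin{equation}\label{eq:start}
|f_0|\ge\LP/4,\qquad|\T|=O(\ell\,|f_0|).
\end{equation}

\subsection{Clusterings and Their Skeletons}
Let $\Delta$ be a sufficiently large absolute constant. We use a parameter $K_1=\poly(\ell)$, fixed in Section~\ref{sec:round}, that depends only on $\ell$ and $\Delta$.

\begin{definition}
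A set $U$ of non-terminal vertices is \emph{loose} if $|\out(U)|\le K_1$ and $|U|>\ell\,|\out(U)|$.
\end{definition}

\begin{theorem}\label{thm:dichotomy}
Let $H$ be a connected instance of size at most $2^\ell$ and maximum degree at most $\Delta$. Let $f$ be a fractional solution with $0<|\T|\le\ell^2|f|$, and let $1\le h\le\ell$. Then we can efficiently either find a loose set in $H$, or route $\Omega(|f|/\ell^{O(1/h)})$ pairs in $H$ with congestion $2h+O(1)$.
\end{theorem}

This theorem is proved in Sections~\ref{sec:repair} and~\ref{sec:round}. We now deduce Theorem~\ref{thm:n} from it.

Let $b=\ell K_1$. A \emph{clustering} is a partition of $V(G)\setminus\T$ into $\alpha(b)$-well-linked sets $C$ with $|\out(C)|\le b$. Its \emph{links} are the edges that do not lie inside a cluster. We begin with the clustering into singletons. Since $G$ is connected and clusters are well-linked, each graph $G_C$ is connected.

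For every cluster $C$ we build a gadget $\Gamma_C$. Start with a reduced tree for the pendant vertices of $G_C$, which we call its leaves. Let $z_0=z(b,\alpha(b))=\poly\log\ell$. If there are at least $z_0$ leaves, group them by Theorem~\ref{thm:group} with $p=z_0$. Choose a representative of each group, and add a constant-degree $\Omega(1)$-expander on the representatives. The gadget has at most $2|\out(C)|$ vertices. By Theorem~\ref{thm:ports}, its edges can be mapped to paths of $G_C$ with congestion $O(1)$.

\begin{claim}
Each $\Gamma_C$ is a $(1/\gamma)$-expander, where $\gamma=O(z_0)$.
\end{claim}
\begin{proof}
This is clear if there are fewer than $z_0$ leaves. Otherwise consider a cut with $x$ edges. It splits at most $x$ groups, and one of its sides, $S$, contains $O(x)$ representatives. So $S$ contains $O(xz_0)$ leaves. All other vertices have degree at least $3$ in the tree, so their number in $S$ exceeds the number of leaves in $S$ by at most $x$. Hence $|S|=O(xz_0)$.
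\end{proof}

The \emph{skeleton} $H$ of the clustering consists of the terminals, the gadgets, and one edge for each link, joining the two leaves or terminals that correspond to it. It is connected and has maximum degree at most $\Delta$. A routing in $H$ gives a routing in $G$ whose congestion is larger by a constant factor.

The solution $f_0$ induces demands between the leaves of each gadget, of total at most $1$ per leaf. By the claim and the flow-cut gap, they can be routed in the gadget with congestion $O(\gamma\log b)$. So $H$ has a fractional solution $f$ with $|f|\ge|f_0|/\poly\log\ell$. By~\eqref{eq:start}, $|\T|\le\ell^2|f|$. We apply Theorem~\ref{thm:dichotomy}. If it returns a routing, we are done. Otherwise we use the next claim.

\begin{claim}
Given a loose set $U$ in $H$, we can efficiently find a clustering with fewer links.
\end{claim}
\begin{proof}
Let $x=|\out_H(U)|\ge1$. Let $U^*$ be the union of the gadgets that have more than half of their vertices in $U$. By the previous claim, $U$ and $U^*$ differ in at most $\gamma x$ vertices. As $\ell$ is large and $\gamma=\poly\log\ell$,
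\[x^*:=|\out_H(U^*)|\le(1+\Delta\gamma)x\le b,\qquad|U^*|\ge(\ell-\gamma)x>6x^*.\]
If $y$ links have both ends in $U^*$, then $|U^*|\le2(2y+x^*)$, and so $y>x^*$. Let $S$ be the union of the clusters whose gadgets form $U^*$. Then $|\out_G(S)|=x^*$. Repartition $S$ by Theorem~\ref{thm:wl}. The number of links inside $S$ drops from $y$ to at most $x^*/2$.
\end{proof}

We thus obtain a routing after at most $|E(G)|$ improvements. Each skeleton is built afresh from $G$ and $f_0$, so the losses do not accumulate. This proves Theorem~\ref{thm:n}.

\subsection{Repair Networks}\label{sec:repair}
From now on we work in a graph $H$ as in Theorem~\ref{thm:dichotomy}.

\begin{definition}
A \emph{$(D,\eta,K)$-repair network} consists of a partition of $V(H)$ into \emph{cells}, an edge set $F$, a forest $\R$ with at most $2^{\ell+1}$ edges, and a map $\pi:V(H)\to V(\R)$.

A \emph{request} is a pair $(u,v)$ such that $\pi(u)$ and $\pi(v)$ lie in the same tree of $\R$. It \emph{crosses} the edges of the tree path between them. We require:
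\begin{enumerate}
\item Each cell is incident with at most $D$ edges, and $|F|\le2K|\T|$.
\item The ends of every edge outside $F$ form a request. For each $\tau\in E(\R)$, the set $\delta_\tau$ of edges outside $F$ that cross $\tau$ has size at least $K$.
\item Suppose a collection of requests has at most two endpoints in each cell, and at most $\eta|\delta_\tau|$ of its requests cross each $\tau$. Then it can be efficiently routed in $H$ with congestion $O(1)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:repair}
There are $D=\poly(\ell)$ and $\eta=1/\poly(\ell)$ such that, for any integer $K\ge100\ell/\eta$ and for $K_1=4K\ell$, we can efficiently find either a loose set or a $(D,\eta,K)$-repair network.
\end{theorem}

It is important that $D$ and $\eta$ do not depend on $K$.

\begin{proof}
Evaluate $\rho,\beta,\kappa$ at $2^\ell$, and set
\[z=z(2^\ell,\ell^{-3}),\quad g=12\ell\Delta z,\quad D=3g\Delta,\quad r=\lceil\rho\ell\rceil,\quad\theta=\frac1{4D^3r},\quad\eta=\frac{\theta}{\kappa\beta}.\]

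\emph{Cores.} A \emph{core} is either a single terminal, or a set of at least $K_1$ non-terminals that induces an $\ell^{-3}$-expander. We maintain a family of disjoint cores, which initially consists of the terminals. Let $Y$ be the set of vertices in no core. We test whether all vertices of $Y$ can simultaneously send one unit each to the cores, with congestion $4\ell$.

If they cannot, a minimum cut gives $U\subseteq Y$ with $|U|>4\ell|\out(U)|$. Run the algorithm of~\cite{ARV} on $H[U]$. If the number of edges in its cut is less than $1/(4\ell^2)$ times the size of the smaller side, split along the cut and recurse on both sides. A vertex is on the smaller side at most $\ell$ times, so at most $|U|/(4\ell)$ edges are cut. The final parts $W$ induce $\ell^{-3}$-expanders, and $\sum_W|\out(W)|<|U|/\ell$. Hence some part has $|W|>\ell|\out(W)|$. If $|W|<K_1$, then $W$ is loose and we stop. Otherwise we add $W$ as a core and test again. We may therefore assume that the test succeeds.

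\emph{Cells and districts.} Each terminal is a cell. We partition every other core into cells by Theorem~\ref{thm:group}, using $p=z$ and a spanning tree of the core. All these are \emph{inner} cells. We partition $Y$ into \emph{outer} cells using $p=g$ and a spanning tree of $H$. If $0<|Y|<g$, then $Y$ is the only outer cell. Every cell is incident with at most $D$ edges.

There are edge-disjoint \emph{access paths} joining the outer cells to distinct inner cells. If there is one outer cell, this follows from connectivity. Otherwise take the flow from the test, stopped when it first reaches a core, and divide the flow originating in each outer cell by the size of that cell. Each outer cell now sends one unit and each edge carries at most $4\ell/g$. Each inner cell receives at most $3z\Delta\cdot4\ell/g=1$. Flow integrality gives the paths.

The \emph{district} of a core is the union of the core and the outer cells whose access paths end in it. Districts have the following property.
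\begin{quote}
$(*)$ If each of a collection of pairs lies within one district, and each cell contains $O(1)$ endpoints, then the pairs can be routed with congestion $O(1)$.
\end{quote}
To see this, move every endpoint in an outer cell to the core, along the tree of its cell and the access path. Then apply Theorem~\ref{thm:ports} inside each non-terminal core.

\emph{The forest.} Let $Q$ be obtained from $H$ by identifying the vertices of each district and deleting loops. Split $Q$ recursively along cuts with fewer than $K$ edges. We end with $m$ pieces, each of them $K$-edge-connected or a single vertex. Let $F$ be the set of edges between different pieces, so that $|F|<Km$.

If $m>2|\T|$, then more than $m/2$ pieces contain no terminal, and one of these has fewer than $4K$ outgoing edges. It contains a core with at least $K_1=4K\ell$ vertices, so the union of its districts is loose.

Otherwise $|F|\le2K|\T|$. Let $\R$ be the union of the trees that Theorem~\ref{thm:tree} gives for the pieces, where a one-vertex piece gets a one-vertex tree. Let $\pi$ map each vertex to its district. Properties 1 and 2 hold.

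\emph{Routing the requests.} Each cell independently picks at most one incident edge, every such edge having probability $1/D$. An edge of $Q$ is \emph{selected} if both of its cells pick it. It then receives a uniformly random color from $\{1,\ldots,r\}$.

Consider a color, and a cut of a piece with $x\ge K$ edges. Among these edges there are at least $x/(2D)$ no two of which share a cell. They receive the color independently, with probability $1/(D^2r)$ each. By the Chernoff bound, the cut has fewer than $\theta x$ edges of this color with probability at most $e^{-\theta x/4}$. Since $\theta K\ge100\ell$, the total failure probability over all colors, pieces and cuts is at most
\[r\,2^\ell\sum_{j\ge1}2^{2\ell(j+1)}e^{-25\ell j}<1/2.\]
Assume that there is no failure.

Take requests as in Property 3. By Theorem~\ref{thm:tree}, a cut of a piece with $x$ edges separates at most $\eta\kappa x=\theta x/\beta$ of them. So the edges of each single color support a fractional routing of all the requests in $Q$, with congestion $1$. Go through the colors in order. In each color, use Theorem~\ref{thm:CL} to route a $1/\rho$ fraction of the remaining requests. As $2^\ell(1-1/\rho)^r<1$, none remain at the end.

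The resulting paths in $Q$ use only selected edges, each at most twice. Every cell is incident with at most one selected edge. To turn these paths into paths of $H$, we have to connect pairs of vertices within districts, with at most four endpoints per cell. This is possible by $(*)$.
\end{proof}

\subsection{Finding the Routing}\label{sec:round}
We now finish the proof of Theorem~\ref{thm:dichotomy}. With $D$ and $\eta$ from Theorem~\ref{thm:repair}, set
\[L=2\ell D,\quad q=\frac{\eta}{24L},\quad\Lambda=\frac{20\ell}{q}+4L,\quad K=\Big\lceil\frac{90\Lambda\ell}{\eta}\Big\rceil,\quad K_1=4K\ell,\quad\eps=\frac14(40LK\ell^2)^{-1/h}.\]
Then $1/\eps=4\ell^{O(1/h)}$, and $(2\eps)^h\le1/(40LK\ell^2)\le\eta/(18L)$. By Theorem~\ref{thm:repair}, we may assume that we have a $(D,\eta,K)$-repair network.

For a connected subgraph $Z$ of $H-F$, let $\spn(Z)$ be the minimal subtree of $\R$ containing $\pi(V(Z))$. It contains an edge $\tau$ exactly when $Z$ contains an edge of $\delta_\tau$.

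Split each path $P$ in the support of $f$ into consecutive \emph{segments} having between $L$ and $2L$ edges. A path with fewer than $L$ edges is a single segment. For a segment $\sigma$, let $\sigma^+$ be the union of $\sigma$ and its neighboring segments on $P$. Call $\sigma$ \emph{exposed} if it is the first or last segment, or if $\sigma^+$ contains an edge of $F$. Otherwise $\sigma$ is \emph{sheltered}. Only sheltered segments will be repaired.

Say that $P$ is \emph{$\tau$-sensitive at} an edge $e$ if $e$ lies in a sheltered segment $\sigma$ of $P$ with $\tau\in\spn(\sigma^+)$. Let $w_\tau(e)\le1$ be the total weight of the paths that are $\tau$-sensitive at $e$. This measures how much repair traffic across $\tau$ an overload at $e$ can cause. We extend $w_\tau$ additively to edge sets. A path $P$ is $\tau$-sensitive at no more than $6L|P\cap\delta_\tau|$ edges, and $\sum_Pf(P)|P\cap\delta_\tau|\le|\delta_\tau|$. Therefore
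\begin{equation}\label{eq:w}
w_\tau(E(H))\le6L|\delta_\tau|.
\end{equation}

\paragraph{Step 1: Shortcutting a Path.}
Fix a path $P$ with segments $\sigma_1,\ldots,\sigma_m$. For each edge $e$ of each sheltered segment $\sigma$ of $P$, we make two trials, an \emph{entry} trial and an \emph{exit} trial. All trials are independent.

A trial picks at most one path through $e$, where $P'$ has probability $qf(P')$. If it picks $P'$, and the segment $\sigma'$ of $P'$ containing $e$ is sheltered, then $\sigma$ receives the subtree $\spn(\sigma\cup(\sigma')^+)$. We call this subtree an entry or exit \emph{ticket}, according to the trial.

The probability that a trial gives a ticket containing $\tau$ is at least $qw_\tau(e)$ and at most $q$. It equals $qw_\tau(e)$ if $\sigma$ avoids $\delta_\tau$. At most $2L|P\cap\delta_\tau|$ edges of $P$ lie in segments that meet $\delta_\tau$. With~\eqref{eq:w}, this gives
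\begin{equation}\label{eq:tickets}
\sum_Pf(P)\Pr[\text{some ticket of $P$ contains }\tau]\le2q(6L+2L)|\delta_\tau|=16qL|\delta_\tau|.
\end{equation}

Now walk from $\sigma_1$ to $\sigma_m$ as follows. From $\sigma_j$, go to the last segment $\sigma_{j'}$ with $j'>j$ that has an entry ticket sharing an edge with an exit ticket of $\sigma_j$. If there is no such segment, go to $\sigma_{j+1}$. Let $I(P)$ be the set of edges of the sheltered segments that the walk visits.

\begin{claim}\label{cl:short}
With probability at least $0.9$, we have $w_\tau(I(P))\le\Lambda$ for all $\tau\in E(\R)$.
\end{claim}
\begin{proof}
Fix $\tau$. The trials of one type at a sheltered segment $\sigma$ \emph{fail} if they give no ticket containing $\tau$. This has probability at most $e^{-qw_\tau(\sigma)}$. Suppose we examine the trials of one type at distinct sheltered segments, in a possibly adaptive order, until the first success. The quantity that equals $e^{q\cdot(\text{weight examined})}$ before the first success, and $0$ afterwards, is a supermartingale. So the failing segments have total weight at most $10\ell/q$, except with probability $e^{-10\ell}$.

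Apply this first to the entry trials, scanning $P$ backwards. Let $\sigma_v$ be the last segment with an entry ticket containing $\tau$. The sheltered segments after it have weight at most $10\ell/q$. Next fix all entry trials, and apply the bound to the exit trials along the walk. Let $\sigma_u$ be the first visited segment with an exit ticket containing $\tau$. The sheltered segments visited before it have weight at most $10\ell/q$.

If $\sigma_u$ or $\sigma_v$ does not exist, the corresponding bound covers all of $I(P)$. Otherwise every segment visited after $\sigma_u$ has index at least $v$. Thus $w_\tau(I(P))\le20\ell/q+w_\tau(\sigma_u)+w_\tau(\sigma_v)\le\Lambda$. A union bound over at most $2^{\ell+1}$ edges $\tau$ completes the proof.
\end{proof}

\paragraph{Step 2: Rounding.}
Independently for each pair $i$, sample at most one of its paths, where $P$ has probability $\eps f(P)$. Run Step 1 on the sampled path $P_i$. The pair is \emph{active} if a path is sampled and the conclusion of Claim~\ref{cl:short} holds for it. Put $I_i=I(P_i)$ for active pairs, and $I_i=\emptyset$ for the others.

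A visited sheltered segment of an active pair $i$ is \emph{blocked} if one of its edges lies in at least $h$ of the sets $I_1,\ldots,I_{i-1}$. Let $\Phi_i\subseteq\R$ be the union of all tickets of $P_i$ and of the trees $\spn(\sigma^+)$ for its blocked segments $\sigma$. For inactive pairs $\Phi_i$ is empty.

\begin{claim}\label{cl:load}
With probability at least $1-2^{-10\ell}$, each $\tau\in E(\R)$ lies in at most $\eta|\delta_\tau|$ of the forests $\Phi_i$.
\end{claim}
\begin{proof}
Fix $\tau$ and reveal the pairs in order. We use~\eqref{eq:tail} with $t=10\ell$ throughout. Let $A_j$ be the set of edges that lie in at least $j$ of the sets $I_i$, so $A_0=E(H)$.

For $0\le j<h$, let $X_i$ be the $w_\tau$-weight of those edges of $I_i$ that lie in exactly $j$ earlier sets. Then $X_i\le\Lambda$ and $\sum_iX_i=w_\tau(A_{j+1})$. An edge lying in exactly $j$ earlier sets belongs to $A_j$. Also, $I_i$ is independent of the earlier pairs, and $\sum_i\Pr[e\in I_i]\le\eps$ for each edge $e$. So the conditional expectations of the $X_i$ sum to at most $\eps w_\tau(A_j)$, and~\eqref{eq:tail} gives
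\[w_\tau(A_{j+1})\le2\eps\,w_\tau(A_j)+10\Lambda\ell.\]
Using~\eqref{eq:w} and $2\eps\le1/2$, we conclude that
\[w_\tau(A_h)\le(2\eps)^h\cdot6L|\delta_\tau|+20\Lambda\ell\le\tfrac13\eta|\delta_\tau|+20\Lambda\ell.\]

Now let $Y_i$ be the indicator of $\tau\in\Phi_i$. If $Y_i=1$, then either a ticket of $P_i$ contains $\tau$, or $P_i$ is $\tau$-sensitive at an edge lying in at least $h$ earlier sets. By~\eqref{eq:tickets} and the definition of $w_\tau$, the conditional expectations of the $Y_i$ sum to at most $16\eps qL|\delta_\tau|+\eps w_\tau(A_h)$. So~\eqref{eq:tail} gives
\[\sum_iY_i\le8qL|\delta_\tau|+w_\tau(A_h)+10\ell\le\tfrac23\eta|\delta_\tau|+30\Lambda\ell\le\eta|\delta_\tau|,\]
where the last step uses $|\delta_\tau|\ge K$. The total failure probability is at most $(h+1)2^{\ell+1}e^{-10\ell}\le2^{-10\ell}$.
\end{proof}

An active pair \emph{survives} if no edge of its exposed segments lies on $h$ or more other sampled paths.

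\begin{claim}\label{cl:survive}
The expected number of surviving pairs is at least $\eps|f|/2$.
\end{claim}
\begin{proof}
The expected number of active pairs is at least $0.9\eps|f|$. A given edge lies on at least $h$ sampled paths of other pairs with probability at most $\eps^h$. The exposed segments of $P$ have at most $2L(2+3|P\cap F|)$ edges. Since $|F|\le2K\ell^2|f|$, the expected number of active pairs that do not survive is at most
\[\eps^{h+1}\cdot2L(2|f|+3|F|)\le\eps^{h+1}\cdot16LK\ell^2|f|\le0.4\eps|f|.\qedhere\]
\end{proof}

There are at most $\ell^2|f|$ pairs. So at least $\eps|f|/4$ of them survive with probability at least $\eps/(4\ell^2)$, which is much larger than $2^{-10\ell}$. After polynomially many repetitions, we get an outcome with this many survivors in which the conclusion of Claim~\ref{cl:load} also holds.

\paragraph{Step 3: Repairing the Paths.}
We route all the surviving pairs. We \emph{keep} their visited segments that are not blocked. An edge lies in at most $h$ kept exposed segments and at most $h$ kept sheltered segments. A pair with a single segment is already routed.

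Any $j$ kept segments of length at least $L$ contain at least $jL/(2h)$ distinct edges, so they meet at least $jL/(2hD)\ge j$ cells. By Hall's theorem we can choose a vertex $a(\sigma)$ on each such segment $\sigma$, so that the chosen vertices lie in distinct cells.

Fix a surviving pair $i$ with more than one segment. Build an auxiliary graph from $\Phi_i$ by adding a node for each kept segment $\sigma$ of $P_i$. Join $\sigma$ to $\pi(a(\sigma))$ if that vertex belongs to $\Phi_i$. Also join kept segments that are consecutive on $P_i$.

The first and last segments of $P_i$ are kept, and we claim that they are connected in this graph. Represent a kept segment by its node, and a blocked segment $\sigma$ by the subtree $\spn(\sigma^+)$. Consider a step of the walk from $\sigma$ to $\sigma'$.
\begin{itemize}
\item Suppose the step is made because of two tickets. These tickets intersect, and they contain $\pi(V(\sigma))$ and $\pi(V(\sigma'))$ respectively.
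\item Otherwise $\sigma$ and $\sigma'$ are consecutive. If both are kept, they are adjacent. If one of them is blocked, its subtree contains $\pi(V(\sigma)\cup V(\sigma'))$.
\end{itemize}
In each case the two representatives are connected, which proves the claim.

Take a simple path from the first segment to the last in the auxiliary graph. Whenever it leaves a segment $\sigma$, passes through $\Phi_i$ and arrives at a segment $\sigma'$, issue the request $(a(\sigma),a(\sigma'))$. The requests of pair $i$ cross only edges of $\Phi_i$, each at most once. Over all pairs, each cell contains at most two endpoints. By Claim~\ref{cl:load}, the repair network routes all requests with congestion $O(1)$.

Together with the kept segments, these paths connect at least $\eps|f|/4$ pairs with congestion $2h+O(1)$. This proves Theorem~\ref{thm:dichotomy}.

\appendix
\section{Table of Parameters}
Each parameter depends only on $\ell$, $h$ and the parameters listed before it.

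\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
$z$, $g$&$z(2^\ell,\ell^{-3})$, $12\ell\Delta z$&Grouping parameters for inner and outer cells\\\hline
$D$&$3g\Delta$&Bound on the edges incident with a cell\\\hline
$\eta$&$1/(4D^3\lceil\rho\ell\rceil\kappa\beta)$&Share of a cut available for repairs\\\hline
$L$&$2\ell D$&Segment length\\\hline
$q$&$\eta/(24L)$&Ticket rate\\\hline
$\Lambda$&$20\ell/q+4L$&Influence of one path on one cut\\\hline
$K$&$\lceil90\Lambda\ell/\eta\rceil$&Connectivity of the pieces\\\hline
$K_1$, $b$&$4K\ell$, $\ell K_1$&Boundary bounds for loose sets and clusters\\\hline
$\eps$&$\frac14(40LK\ell^2)^{-1/h}$&Sampling rate\\\hline
\end{tabular}
\end{center}

\section{Proof of Theorem~\ref{thm:ports}}\label{app:groups}
We use the following construction from~\cite[Sections 3.2--3.4]{Chu}, combined with the standard transformation.
\begin{quote}
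Let $X'$ be a vertex set of sufficiently large even size, such that every matching on $X'$ can be routed fractionally with congestion $2$. Then one can efficiently find a regular graph $Y$ of degree $d_Y=O(\log^2|X'|)$ on $|X'|/\poly\log|X'|$ vertices of $X'$, which w.h.p.\ is a $\frac12$-expander. One also gets connected subgraphs $C_v\ni v$ for $v\in V(Y)$, and a path from $C_u$ to $C_v$ for each edge $uv$ of $Y$. Every edge lies in at most $12$ of the subgraphs and at most $2$ of the paths.
\end{quote}

A pair inside one set $X_i$ is routed along the tree of that set. So we may assume $r\ge2$, and hence $|X|\ge2z(d,\alpha)$. Put $p=\lceil\beta(d)/\alpha\rceil$. Split $X$ into \emph{small groups} by Theorem~\ref{thm:group} with this $p$. Let $X'$ contain one vertex of each small group, omitting one vertex if needed for parity.

Any matching on $X'$ can be routed fractionally with congestion $2$. Indeed, each matched vertex spreads its unit over $p$ members of its small group along the group's tree. The remaining demands are at most $1/p$ per vertex of $X$, so they can be routed with congestion $\beta(d)/(\alpha p)\le1$. We can therefore construct $Y$, with $|V(Y)|\ge\alpha|X|/\poly\log d$. We repeat the construction until~\cite{ARV} certifies that $Y$ has expansion at least $1/\poly\log d$.

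By~\cite{LR}, there is an integer $\lambda=\poly\log d$ such that every matching on $V(Y)$ can be routed fractionally in $Y$, on paths with at most $\lambda$ vertices, with load at most $\lambda$ on each vertex. Put $s=8\lambda^2$. Take a rooted spanning tree of $Y$, and repeatedly remove a lowest subtree with at least $s$ vertices. This gives disjoint connected \emph{bunches} of size between $s$ and $d_Ys$, which cover all but fewer than $s$ vertices. If $z(d,\alpha)\ge p$ is a large enough $\poly\log d/\alpha$, there are at least $|X|/z(d,\alpha)\ge r$ bunches. Keep $r$ of them, and choose a root in each.

We show that every matching on the roots can be routed with congestion $O(1)$, by the local lemma argument of~\cite{LRS}. For each matched pair of bunches, match $s$ vertices of one to $s$ vertices of the other. Route all these demands fractionally in $Y$ and divide by $s$. Each pair of bunches then draws one path from its unit flow.

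Let $B_{ij}$ be the event that paths $i$ and $j$ intersect. For each $i$, we have $\sum_j\Pr[B_{ij}]\le\lambda^2/s=1/8$. The local lemma therefore applies with weights $2\Pr[B_{ij}]$, and~\cite{MT} finds vertex-disjoint paths. Extend them to the roots inside the bunches. Each vertex of $Y$ is now on at most two paths, so the embedding of $Y$ gives a routing with congestion at most $28$.

Finally, choose a vertex $x_i\in X_i$ for each $i$. There is a flow of congestion $3$ in which each $x_i$ sends one unit and each root receives one unit. In it, $x_i$ spreads its unit over $p$ members of $X_i$, and each root collects from $p$ members of its small group. Well-linkedness joins these two sets of $rp$ vertices with congestion $1/(\alpha p)\le1$. By integrality, the vertices $x_i$ are joined to distinct roots by paths of congestion $3$.

The pairs joining different sets $X_i$ form a multigraph of maximum degree at most $h$ on $\{1,\ldots,r\}$. Split it into at most $2h$ matchings. Route each matching through the trees of the $X_i$, the paths just found, and the roots. The total congestion is $O(h)$.\qed

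\section{Proof of Theorem~\ref{thm:size}}\label{app:size}
We may assume that $\LP\ge1$ and $n>2^{\log^2k}$. Running time $\poly(n)\cdot2^{O(\log^2k)}$ is then polynomial. Put $N=3k$. Families of paths are multisets.

\begin{definition}
Let $\mathcal Q$ be a family of paths with union $B$. A \emph{model} of $\mathcal Q$ is an undirected graph $H$, whose vertices include the ends of the paths of $\mathcal Q$, such that:
\begin{enumerate}
\item The pairs of ends of the paths of $\mathcal Q$ can all be routed in $H$ with congestion $1000N$.
\item Any family of paths in $H$ between ends of paths of $\mathcal Q$, with congestion $h$, can be efficiently turned into a family of paths in $B$ with the same ends and congestion $1000h$. Edge directions are ignored.
\end{enumerate}
\end{definition}

The graph $B$ is itself a model. If $|\mathcal Q|\le1000N$, then reduced trees for the ends, one in each component of $B$, form a model with $O(|\mathcal Q|)$ edges. A model of a subdivision of $\mathcal Q$ is also a model of $\mathcal Q$.

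Models can be \emph{glued}. Suppose we cut the paths into pieces, and distribute the pieces among families whose unions are edge-disjoint. Take disjoint models of these families, and identify the copies of each common end. The result is a model of the original family. For Property 1, concatenate the paths. For Property 2, split each path at the identified vertices, and lift the parts within their own models.

\paragraph{Step 1: Shortest Paths.}
Let $x_i$ be the flow of pair $i$ in an optimal fractional solution, and put $m_i=\lfloor2kx_i\rfloor$. Among the flows that send $m_i$ units for each pair $i$ with congestion $2k$, find one of minimum total load. Give each edge length $1$ plus its optimal dual variable. By complementary slackness, every flow path is a shortest path.

By single-commodity integrality, we can replace the flow of pair $i$ by $m_i$ shortest paths, increasing each edge load by at most $1$. We obtain a family $\mathcal P$ of shortest paths with $k\LP\le|\mathcal P|\le2k^2$. It has at most $N$ paths for each pair and on each edge.

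Any model of $\mathcal P$ has a fractional solution of value $|\mathcal P|/(1000N)=\Omega(\LP)$. So it suffices to find a model of $\mathcal P$ with $2^{O(\log^2k)}$ edges.

\paragraph{Step 2: Acyclic Families.}
A \emph{bundle} is a family of directed paths whose union is acyclic, with at most $N$ paths on each edge.

\begin{claim}\label{cl:bundles}
The paths of $\mathcal P$ can be cut into $O(k^6)$ pieces, which can be oriented and distributed among bundles with edge-disjoint unions.
\end{claim}
\begin{proof}
Fix $Q=(q_0,\ldots,q_m)\in\mathcal P$. Let $B_Q$ be the acyclic digraph formed by all shortest paths from $q_0$ to $q_m$. Write $u\preceq v$ if $v$ is reachable from $u$ in $B_Q$. If $u\preceq v$, then every shortest path from $u$ to $v$ is a directed path of $B_Q$.

For $v\in V(B_Q)$, let $\iota(v)$ be the least $j$ with $v\preceq q_j$. For each $P\in\mathcal P$ that meets $V(B_Q)$, choose $u_P\in V(P)\cap V(B_Q)$ minimizing $\iota$, and \emph{mark} the vertex $q_{\iota(u_P)}$. For each maximal unmarked subpath $q_a,\ldots,q_b$ of $Q$, let $J$ be the subgraph of $B_Q$ induced by $\{v:q_a\preceq v\preceq q_b\}$.

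Suppose that $P$ contains a vertex $v$ of $J$. Then $\iota(u_P)\le\iota(v)\le b$. Since $q_{\iota(u_P)}$ is marked, $\iota(u_P)<a$. Hence $u_P\preceq q_a\preceq v$, and the subpath of $P$ from $u_P$ to $v$ is directed in $B_Q$. A directed path of $B_Q$ meets $J$ in a contiguous part. So $P\cap J$ consists of at most two directed paths, one on each side of $u_P$.

Make each edge of $Q$ at a marked vertex into a further one-edge digraph. Over all $Q$, we get $O(k^4)$ acyclic digraphs that cover the edges of $\mathcal P$, each meeting each path in at most two directed subpaths. Cut the paths at the ends of all these subpaths. Each piece is then either contained in a given digraph or edge-disjoint from it. Assign each piece to the first digraph that contains it, and orient it accordingly.
\end{proof}

\paragraph{Step 3: Modeling a Bundle.}
By Claim~\ref{cl:bundles} and gluing, the next claim completes the proof.

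\begin{claim}
A bundle of $M$ paths has a model with $2^{O(\log^2(2M))}$ edges. It can be found in time polynomial in this bound and in the size of the bundle.
\end{claim}
\begin{proof}
We may assume $w:=M/N>1000$. We cut the bundle into $O(M^3)$ families with edge-disjoint unions. Each of them will either be a bundle of at most $0.9M$ paths, or have a model with $O(M)$ edges. The cutting enlarges the graph by a factor of at most $\poly(M)$. The claim then follows by recursion, of depth $O(\log M)$, and gluing.

Give the vertices consecutive integer times in topological order, and let each edge occupy the interval between the times of its ends. Cut all paths at each time at which some path starts or ends, subdividing edges as needed. This gives at most $2M$ \emph{slabs}. A slab has at most $M$ paths, and all of them run from its first time to its last. We treat each slab separately.

Subdivide the edges of the slab at all half-integer times. This divides the slab into \emph{slices}, and each path has at most two edges in a slice. In a union of consecutive slices, each path lies in one connected component. Call a component a \emph{giant} if it carries more than $0.9M$ paths. Scan the slices in order, and close a \emph{stretch} as soon as the slices scanned since the previous stretch contain a giant. Some slices may be left over at the end. Put $r=10M$.

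\smallskip\noindent\textbf{Case 1: there are fewer than $r$ stretches.}
Cut the paths at both ends of the last slice of each stretch. Such a slice has at most $2M$ edges and is its own model. Every component of the rest of a stretch, and of the leftover slices, carries at most $0.9M$ paths. This gives $O(M^2)$ families of the required kinds.

\smallskip\noindent\textbf{Case 2: there are at least $r$ stretches.}
Fix the giants of $r$ stretches. They are edge-disjoint. In each of them, give profit $1$ to the edges that start at the first time of its stretch. The profit of a directed path across the slab is then the number of these giants it passes through.

Sending $1/N$ along every path gives a flow of value at most $w$, congestion $1$ and profit at least $0.9wr$. By integrality of minimum-cost flow, there are at most $w+1$ edge-disjoint directed paths across the slab with total profit at least $0.9wr$. Call those of profit at least $2r/3$ \emph{lanes}. Their number $x$ satisfies $x+\frac23(w+1-x)\ge0.9w$, so $x\ge w/2$.

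Build a flow network on the slab as follows.
\begin{itemize}
\item Each edge is undirected and has capacity $100$.
\item The source has an arc of capacity $1/N$ to each end of each path.
\item Each lane has a new node, with arcs of infinite capacity from the vertices of the lane, and an arc of capacity $100$ to the sink.
\end{itemize}
Take a minimum cut. Let $U$ and $W$ be the sets of slab vertices on its source side and sink side, respectively. The cut has capacity at most $2w$. Hence $|\out(U)|\le w/50$, and at most $w/50$ lanes meet $U$.

Call a lane or a giant \emph{clean} if it lies inside $W$. Clean lanes exist. Any two clean lanes, equal or not, pass through at least $r/3$ common giants. A giant that meets $W$ is clean unless it contains an edge of $\out(U)$. So the two lanes share at least $r/3-w/50\ge3w$ clean giants.

The paths traverse edges of $\out(U)$ at most $Nw/50=M/50$ times. Cut them before and after each such traversal, and discard pieces with no edges. We obtain three families. The family on $\out(U)$ is its own model, with $O(M)$ edges. A piece inside $U$ is either adjacent to a traversal, or is a whole path that avoids a fixed clean giant. So the pieces inside $U$ form a bundle of at most $0.12M$ paths. It remains to model the pieces inside $W$, whose number is between $0.9M$ and $1.02M$.

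A maximum flow saturates the source arcs into $W$ and the edges from $U$ to $W$, and sends nothing back across the cut. Each edge of $\out(U)$ accounts for at most $N$ ends of pieces inside $W$. Therefore there is a flow inside $W$ in which every end of such a piece sends $1/N$ to the clean lanes, while each edge carries, and each lane receives, at most $100$ units. Since the clean lanes are joined by clean giants, all these ends lie in one component of the subgraph induced by $W$.

Take a reduced tree for the ends inside this component. Group the ends, with multiplicity, by Theorem~\ref{thm:group} with $p=N$. There are at most $3w$ groups, and each sends at least one unit. By integrality, each group has a representative with a \emph{feeder} path to a clean lane, such that each edge and each lane is used by at most $100$ feeders. The model is the reduced tree together with a new hub vertex, which has one edge to the representative of each group. It has $O(M)$ edges.

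For Property 1, join each end to the hub through the subtree of its group. This has congestion at most $3N$.

For Property 2, take paths of congestion $h$ in the model. The tree edges lift directly. The paths pass through the hub fewer than $3wh$ times. Replace each passage by a walk along a feeder, its lane, a clean giant shared by the two lanes, the second lane and the second feeder. Each passage has at least $3w$ choices of giant, so we can choose greedily and use each giant at most $h$ times. The tree, feeders, lanes and giants then contribute congestion at most $h+100h+100h+h\le1000h$. All of them lie inside $W$, as required.
\end{proof}

\end{document}
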